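\documentclass[11pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\dic}{\vec{\chi}}
\newcommand{\dcl}{\vec{\omega}}
\newcommand{\dmin}{\Delta_{\min}}
\newcommand{\dgeo}{\widetilde{\Delta}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{The dichromatic number of digraphs with bounded out-degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\setlength{\parskip}{\medskipamount}
\setlength{\parindent}{0pt}
\noindent
The \emph{dichromatic number} of a digraph is the least number of acyclic sets that partition its vertices. A \emph{biclique} is a set of vertices, every two of which are joined in both directions.

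We show that a digraph with maximum out-degree $\Delta$ and largest biclique of size $\omega$ has dichromatic number at most $\frac12(\Delta+1+\omega)+O\big((\Delta+1-\omega)^{5/6}\big)$, whatever its in-degrees are. This is tight apart from the error term. We deduce a conjecture of Kawarabayashi and Picasarri-Arrieta on digraphs in which each vertex has small in-degree or small out-degree, and we determine the best constant in it asymptotically.

We also explain what our result gives when the geometric mean of the in-degree and the out-degree is bounded.
\end{abstract}

\section{Introduction}

A set of vertices in a digraph $D$ is \emph{acyclic} if it spans no directed cycle. The \emph{dichromatic number} $\dic(D)$, introduced by Neumann-Lara \cite{neumann-lara} in 1982, is the least number of acyclic sets that partition $V(D)$. Two vertices that are joined in both directions form a \emph{digon}, which counts as a directed cycle, and a \emph{biclique} is a set in which every two vertices form a digon. If each edge of a graph $G$ is replaced by a digon, then the dichromatic number becomes $\chi(G)$ and bicliques become cliques, so every colouring problem for graphs has a directed counterpart. A well-known example is the conjecture of Reed \cite{reed} that $\chi \le \lceil \frac12(\Delta+1+\omega)\rceil$ for every graph with maximum degree $\Delta$ and clique number $\omega$. Reed proved that $\chi \le \lceil (1-\eps)(\Delta+1)+\eps\omega\rceil$ for some $\eps>0$, and Hurley, de Joannis de Verclos and Kang \cite{hjk} obtained $\eps=0.119$ for large $\Delta$.

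Kawarabayashi and Picasarri-Arrieta \cite{kp} extended Reed's theorem to digraphs, with cliques replaced by bicliques and $\Delta$ replaced by $\dgeo(D)=\max_v\sqrt{d^+(v)d^-(v)}$. This parameter involves both degrees of each vertex. The greedy bound needs only the smaller one: we have $\dic(D)\le\dmin(D)+1$, where $\dmin(D)=\max_v\min\{d^+(v),d^-(v)\}$.

Here we consider the Reed-type problem in which only one degree of each vertex is bounded. Let $\dcl(D)$ be the maximum of $|X|+|Y|$ over disjoint, possibly empty, bicliques $X$ and $Y$ such that all edges from $X$ to $Y$ are present. Kawarabayashi and Picasarri-Arrieta \cite[Conjecture 8.2]{kp} conjectured that there is $\eps>0$ such that every digraph satisfies
\begin{equation}\label{eqn:conj}
\dic(D)\le\big\lceil(1-\eps)(\dmin(D)+1)+\eps\,\dcl(D)\big\rceil,
\end{equation}
and they suggested that $\eps=1/2$ may be possible. The conjecture has been open even for oriented graphs, that is, digraphs without digons (see the recent account in \cite{cdkwy}). For these, Picasarri-Arrieta \cite{picasarri} proved that $\dic\le\max\{2,\dmin\}$, and Harutyunyan, Kawarabayashi, Picasarri-Arrieta and Puig i Surroca \cite{hkpp} improved this to $\dmin-1$ when $\dmin$ is large.

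Our purpose is to prove \eqref{eqn:conj}, with the asymptotically best constant. The main result concerns out-degrees. In the next two statements $C$ is an absolute constant, and $\Delta$ and $\omega$ are integers with $1\le\omega\le\Delta+1$.

\begin{thm}\label{thm:main}
Let $D$ be a digraph whose out-degrees are at most $\Delta$ and whose bicliques have size at most $\omega$. Then
\[
\dic(D)\le\frac{\Delta+1+\omega}{2}+C(\Delta+1-\omega)^{5/6}.
\]
\end{thm}

\begin{cor}\label{cor:min}
The same bound holds for every digraph $D$ with $\dmin(D)\le\Delta$ and $\dcl(D)\le\omega$. In particular, there is $\eps>0$ such that \eqref{eqn:conj} holds for all digraphs. Moreover, any $\eps<1/2$ may be taken once $\dmin(D)+1-\dcl(D)$ is sufficiently large in terms of $\eps$.
\end{cor}

The constant $1/2$ cannot be improved. For Theorem~\ref{thm:main}, replace each vertex of a directed triangle by a biclique of size $t$. Then $\Delta=2t-1$, $\omega=t$ and acyclic sets have size at most $2$, so $\dic\ge 3t/2=(\Delta+1+\omega)/2$. For Corollary~\ref{cor:min}, do the same with a $5$-cycle of digons.

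For oriented graphs, Corollary~\ref{cor:min} gives $\dic\le(1/2+o(1))\dmin$. As $\dmin\le\dgeo$, this includes the asymptotic form of a conjecture of Harutyunyan and Mohar \cite{harutyunyan-mohar}. When all edges lie in digons, we get Reed's bound up to a lower order term. We do not know how to remove the error term, so \eqref{eqn:conj} with $\eps$ exactly $1/2$ remains open.

The next section contains the proofs, and Section~\ref{sec:conclusion} returns to the parameter $\dgeo$. Digraphs are finite and have no loops or parallel edges, and logarithms are natural.

\section{The proof}

Our starting point is the exchange argument that Letzter and Sudakov \cite{letzter-sudakov} used to find large acyclic sets with small components. It goes back to Erd\H{o}s and Szemer\'edi \cite{erdos-szemeredi}, by way of Ben-Eliezer, Krivelevich and Sudakov \cite{bks}. One takes a largest set of the desired kind, finds outside vertices whose neighbours in it all lie in the same small set $S$, and trades $S$ for a larger acyclic set of these vertices.

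We apply this to the classes of a largest partial colouring, counting only out-neighbours and taking $|S|=1$. If two uncoloured vertices have the same unique out-neighbour in some class, then they form a digon, since otherwise they could replace it. For independent sets in graphs, this observation underlies the bound of Fajtlowicz \cite{fajtlowicz} and the fractional version of Reed's conjecture (see \cite{molloy-reed}).

We shall apply the exchange also to vertices that can be uncoloured by a chain of recolourings. Such a chain can always be continued in more than $\omega$ ways, while the exchange shows that essentially at most $\omega$ chains can merge in one step. Hence the end of a long random chain is well spread. Long recolouring chains have been used to a similar effect in edge-colouring \cite{bernshteyn,grebik-pikhurko}. Our main tool is the following lemma, in which a \emph{partial colouring} gives some of the vertices $v$ a colour from a list $L(v)$, so that all colour classes are acyclic.

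\begin{lem}\label{lem:partial}
Let $\Delta$ be sufficiently large, let $1\le\omega\le\Delta+1$ and put $g=\lceil\Delta^{5/6}\rceil$. Let $D$ be a digraph with out-degrees at most $\Delta$ and bicliques of size at most $\omega$, whose underlying graph has maximum degree at most $\exp(\Delta^{1/5})$. Suppose that $|L(v)|\ge(\Delta+\omega)/2+g$ for every vertex $v$. Then there is a partial colouring in which every vertex has at most $g$ uncoloured out-neighbours.
\end{lem}

We need some preparation for its proof. Put $s=\omega+g$ and $k=\lceil(s/g)\log\Delta\rceil$. Then
\begin{equation}\label{eqn:parameters}
s\le2\Delta,\qquad k/s\le2\Delta^{-5/6}\log\Delta,\qquad k\le4\Delta^{1/6}\log\Delta\le g/3.
\end{equation}
Call a partial colouring \emph{optimal} if it colours as many vertices as possible. Let $\sigma$ be any optimal colouring, and let $U$ be its set of uncoloured vertices.

A \emph{chain} of length $j\ge0$ is a sequence of vertices $h_0,\dots,h_j$ such that $h_0\in U$, the vertices $h_1,\dots,h_j$ are coloured with distinct colours, and for each $i<j$ the following holds: $\sigma(h_{i+1})\in L(h_i)$, and $h_{i+1}$ is the only out-neighbour of $h_i$ with this colour. The vertices $h_0,\dots,h_{j-1}$ are the \emph{movers} of the chain, and the \emph{target} of $h_i$ is $\sigma(h_{i+1})$. We call $h_j$ the \emph{end} and, if $j\ge1$, we call $\sigma(h_j)$ the \emph{last colour}.

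To \emph{shift} a chain is to uncolour its end and give each mover its target. Each class that changes loses one vertex and gains a vertex with no out-neighbour in the rest of the class. So the result is again an optimal colouring.

Two chains \emph{conflict} if they have a common mover, or if a mover of one and a mover of the other have the same target and form a digon. Part (ii) of the next lemma is our form of the exchange.

\begin{lem}\label{lem:exchange}
\begin{enumerate}
\item[(i)] Every chain of length $j<k$ can be extended to a chain of length $j+1$ in at least $s$ ways.
\item[(ii)] Any two chains of positive length with the same end conflict.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let $h$ be the end. Suppose that $f$ colours of $L(h)$ appear on no out-neighbour of $h$, and that $t$ appear on exactly one. Each of the $f$ colours occurs on the chain, as otherwise we could shift the chain and give this colour to $h$, contrary to optimality. Thus $f\le j$. Counting out-neighbours gives $t+2(|L(h)|-f-t)\le\Delta$, so $t\ge\omega+2g-2j$. At least $\omega+2g-3j\ge s$ of these $t$ colours do not occur on the chain, and each of them gives an extension.

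For (ii), suppose that two chains end at $v$ and do not conflict. Uncolour $v$ and give every mover of either chain its target. Each class gains at most two vertices. These have no out-neighbours among the vertices that remain in the class, and they do not form a digon, so the class stays acyclic. We have coloured two vertices of $U$ and uncoloured only $v$, contrary to optimality.
\end{proof}

Let $\cC_0$ be the set of chains of length $0$. For $j<k$, form $\cC_{j+1}$ by choosing exactly $s$ extensions of each chain in $\cC_j$. Give each chain in $\cC_j$ the \emph{weight} $s^{-j}$, and write $w(\cF)$ for the total weight of a family $\cF$. The extensions of a chain have distinct last colours. Thus extending a family by one step in all the chosen ways preserves its weight, whereas prescribing the colour of the new vertex multiplies the weight by at most $1/s$.

\begin{lem}\label{lem:spread}
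For every vertex $v$ and every $j\le k$, the chains in $\cC_j$ that end at $v$ have total weight at most $1$. For $j=k$, their total weight is at most $\Delta^{-1/3}$.
\end{lem}

\begin{proof}
The case $j=0$ is clear. For $j\ge1$, let $\lambda_j$ be the largest weight of a family of pairwise conflicting chains in $\cC_j$ that all have the same last colour. By Lemma~\ref{lem:exchange}(ii), it suffices to bound $\lambda_j$. Put
\[
\tau=\frac{10k^2\Delta}{s^2}\qquad\text{and}\qquad\gamma=\frac{2\Delta\tau}{g}\le80\Delta^{-1/2}(\log\Delta)^2<1.
\]
Pairwise conflicting chains of length $1$ with the same last colour have distinct movers, and these form a biclique. Hence $\lambda_1\le\omega/s=1-g/s$. We shall prove that if $2\le j\le k$ and $\lambda_i\le1$ for all $i<j$, then
\begin{equation}\label{eqn:recursion}
\lambda_j\le\frac{\omega\lambda_{j-1}+2\Delta\tau}{s}=\Big(1-\frac gs\Big)\lambda_{j-1}+\frac gs\,\gamma.
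\end{equation}
By induction this gives $\lambda_j\le1$ for all $j\le k$, and $\lambda_k\le(1-g/s)^k+\gamma\le\Delta^{-1}+\gamma\le\Delta^{-1/3}$, as required.

Say that a chain $P$ \emph{blocks} a chain $P'$ if some mover of $P'$ is a vertex of $P$, or if some mover of $P'$ other than the last one forms a digon with a mover of $P$ that has the same target. We claim that for every chain $P$ of length at most $k$, every colour $c$ and every $1\le t\le j$,
\begin{equation}\label{eqn:block}
w\big(\{P'\in\cC_t: P'\text{ has last colour }c\text{ and is blocked by }P\}\big)\le\frac{k(k+1)}{s}+\frac{k^2\Delta}{s^2}\le\frac{\tau}{2}.
\end{equation}
Indeed, by our assumption, the chains with a given vertex in a given position $i<t$ have weight at most $1$. For the first kind of blocking there are at most $k$ positions and $k+1$ vertices to consider, and prescribing the last colour gives a factor $1/s$. For the second kind there are at most $k$ positions $i\le t-2$, at most $k$ movers of $P$, and at most $\Delta$ vertices forming a digon with each mover. Here the colours in the two distinct positions $i+1$ and $t$ are prescribed, which gives a factor $1/s^2$. This proves \eqref{eqn:block}.

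Now let $\cF\subseteq\cC_j$ be a non-empty family of pairwise conflicting chains with last colour $c$. Let $\cG\subseteq\cC_{j-1}$ be obtained by deleting the end of each of them, and let $\cG_h$ consist of the chains in $\cG$ that end at $h$. Each $P\in\cG_h$ has exactly one extension in $\cF$. This extension has one more mover, namely $h$, which is its only mover with target $c$. Therefore, for all $P\in\cG_h$ and $P'\in\cG_{h'}$, at least one of the following holds.
\begin{enumerate}
\item[(a)] $h=h'$, or $h$ and $h'$ form a digon.
\item[(b)] $P$ and $P'$ conflict.
\item[(c)] $h$ is a mover of $P'$, or $h'$ is a mover of $P$.
\end{enumerate}

Suppose first that $\sigma(h)=\sigma(h')$. Then $h$ and $h'$ do not form a digon, and (c) fails because the colours on a chain are distinct. If $h=h'$ then (b) holds by Lemma~\ref{lem:exchange}(ii). So $P$ and $P'$ conflict in every case. It follows that the chains in $\cG$ with any given last colour have weight at most $\lambda_{j-1}$.

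Next, call $h$ \emph{heavy} if $w(\cG_h)>\tau$. We claim that two heavy vertices $h,h'$ of different colours form a digon. If they do not, then (b) or (c) holds for all $P\in\cG_h$ and $P'\in\cG_{h'}$. Since the last movers of $P$ and $P'$ have different targets, this implies that one of $P$ and $P'$ blocks the other. But if $P$ and $P'$ are chosen independently and uniformly, then by \eqref{eqn:block} each of these two events has probability less than $1/2$, a contradiction. Hence at most $\omega$ colours appear on heavy vertices, and the chains in $\cF$ whose last mover is heavy have weight at most $\omega\lambda_{j-1}/s$.

Finally, fix $Q\in\cF$, with last mover $x$. The chains in $\cF$ that are blocked by $Q$ have weight at most $\tau/2\le\Delta\tau/s$. Every other chain in $\cF$ still conflicts with $Q$, so its last mover forms a digon with $x$. There are at most $\Delta$ such vertices, and those that are not heavy account for weight at most $\Delta\tau/s$. Adding the three contributions gives \eqref{eqn:recursion}.
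\end{proof}

We use two standard tools (see \cite{molloy-reed}). By Chernoff's bounds, a sum $X$ of independent random variables in $[0,1]$ with mean $\mu$ satisfies $\Pr(X\le\mu/2)\le e^{-\mu/8}$, and $\Pr(X\ge t)\le2^{-t}$ for $t\ge6\mu$. By the local lemma, if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others, where $ep(d+1)\le1$, then with positive probability none of them occurs.

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
Among the optimal colourings, choose $\sigma$ to minimise $Y=\max_z|N^+(z)\cap U|$, and suppose that $Y>g$. We shall decrease $Y$ by shifting many random chains.

Put $\eta=\Delta^{-2/5}$ and fix an order on $U$. Independently, each $u\in U$ becomes \emph{active} with probability $\eta$ and chooses a uniformly random chain $P_u\in\cC_k$ that starts at $u$. Say that a chain $P$ \emph{hinders} a chain $P'$ if they share a vertex, or if there is an edge from a mover of $P'$ to a mover of $P$ with the same target. Call $u$ \emph{successful} if it is active and $P_u$ is not hindered by $P_{u'}$ for any earlier active $u'$.

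Shift the chains of all successful vertices. These chains are vertex-disjoint. A vertex that joins a class has no out-neighbour among the vertices that remain in it, or among those that join it from earlier chains. So the classes stay acyclic and we obtain an optimal colouring $\sigma'$.

We first show that an active vertex is likely to be successful. Put $\rho=k^2/s$, so that $\rho\le8\Delta^{-2/3}(\log\Delta)^2$ by \eqref{eqn:parameters}. For $u\in U$, let
\[
b_u=\sum_{u'}w\big(\{P'\in\cC_k:P'\text{ starts at }u\text{ and is hindered by }P_{u'}\}\big),
\]
where the sum is over the active $u'$ that precede $u$. A chain counted in the term for $u'$ uses one of the $k$ colours of $P_{u'}$ in one of its $k$ steps, so this term is at most $\rho$. By Lemma~\ref{lem:spread}, the chains in $\cC_k$ that hinder a given chain have weight at most $(k+1)^2+k^2\Delta/s\le9\Delta\rho$. Hence $\mathbb{E}\,b_u\le9\eta\Delta\rho=o(1)$. Different vertices $u'$ contribute independently, so Chernoff's bound, applied to $b_u/\rho$, gives
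\begin{equation}\label{eqn:bu}
\Pr(b_u>1/2)\le2^{-1/(2\rho)}\le2^{-\sqrt\Delta}.
\end{equation}

For a vertex $z$, let $A_z$ be the number of active $u$ for which $P_u$ ends in $N^+(z)$, and let $S_z$ be the number of successful vertices in $N^+(z)$. Let $B_z$ be the event that either $A_z\ge\eta g/10$, or both $|N^+(z)\cap U|\ge g/2$ and $S_z\le\eta g/8$.

The variable $A_z$ is a sum of independent indicators. By Lemma~\ref{lem:spread} its mean is at most $\eta\Delta^{2/3}=o(\eta g)$, so $\Pr(A_z\ge\eta g/10)\le2^{-\eta g/10}$. To deal with $S_z$, let $\xi_u$ be the indicator of the event that $u$ is successful or $b_u>1/2$. Given the choices of all earlier vertices, $\xi_u=1$ with probability at least $\eta/2$. So if $|N^+(z)\cap U|\ge g/2$, then the sum of $\xi_u$ over $u\in N^+(z)\cap U$ stochastically dominates a binomial variable with mean at least $\eta g/4$. This sum equals $S_z$ unless $b_u>1/2$ for one of these $u$. Using \eqref{eqn:bu} and $\eta g\ge\Delta^{13/30}$, we obtain
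\[
\Pr(B_z)\le2^{-\eta g/10}+e^{-\eta g/32}+\Delta\,2^{-\sqrt\Delta}\le\exp(-\Delta^{2/5}).
\]

The event $B_z$ is determined by the choices of the vertices within distance $2k+2$ of $z$ in the underlying graph. It is therefore mutually independent of all the other events except at most
\[
\exp\big((4k+5)\Delta^{1/5}\big)=\exp\big(O(\Delta^{11/30}\log\Delta)\big)
\]
of them. By the local lemma, there is an outcome in which no $B_z$ occurs.

In $\sigma'$, the number of uncoloured out-neighbours of $z$ is at most $|N^+(z)\cap U|-S_z+A_z$. If $|N^+(z)\cap U|\ge g/2$ then $S_z>A_z$, so this is less than $Y$. Otherwise it is less than $g/2+\eta g/10<Y$. This contradicts the choice of $\sigma$.
\end{proof}

To finish a partial colouring we use the greedy bound mentioned in the introduction. To see it, colour the vertices one at a time, giving each a colour that is absent from its out-neighbourhood or absent from its in-neighbourhood.

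\begin{lem}\label{lem:greedy}
Every digraph $D$ satisfies $\dic(D)\le\dmin(D)+1$.
\end{lem}

Our next step removes the restriction on in-degrees. We split the vertices into levels, using weights of a kind that also appears in the work of Fan, Lu and Chen \cite{fan-lu-chen}. Each colour then skips every $m$th level, as in Baker's shifting technique \cite{baker}.

\begin{lem}\label{lem:weak}
There is a constant $C_0$ such that, for all $\Delta\ge1$ and $1\le\omega\le\Delta+1$, every digraph $D$ with out-degrees at most $\Delta$ and bicliques of size at most $\omega$ satisfies $\dic(D)\le(\Delta+\omega)/2+C_0\Delta^{5/6}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:greedy}, we may assume that $\Delta$ is large. Let $\pi(v)$ be the sum of $(2\Delta)^{-|W|}$ over all directed walks $W$ that end at $v$, where $|W|\ge0$ is the number of edges of $W$. The sum converges, because $D$ has at most $|V(D)|\Delta^j$ walks of length $j$. We have
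\begin{equation}\label{eqn:weights}
\pi(v)=1+\frac1{2\Delta}\sum_{u\in N^-(v)}\pi(u).
\end{equation}
Define the \emph{level} of $v$ to be $\ell(v)=\lfloor\log_{2\Delta}\pi(v)\rfloor$. By \eqref{eqn:weights}, the level drops by at most $1$ along any edge. Hence the levels visited by a directed cycle form an interval of integers.

Put $m=\lceil\Delta^{1/6}\rceil$, and let $D'$ consist of the edges $uv$ of $D$ with $\ell(v)-\ell(u)<m$. Each in-neighbour $u$ of $v$ in $D'$ has $\pi(u)\ge(2\Delta)^{\ell(v)-m+1}$, and by \eqref{eqn:weights} these weights sum to less than $(2\Delta)^{\ell(v)+2}$. So the underlying graph of $D'$ has maximum degree at most $(2\Delta)^{m+1}+\Delta\le\exp(\Delta^{1/5})$.

Let $g=\lceil\Delta^{5/6}\rceil$ and $q=\lceil(\Delta+\omega)/2\rceil+3g$. Let $L(v)$ be the set of $a\in\{1,\dots,q\}$ with $a\not\equiv\ell(v)\pmod m$. Since $\lceil q/m\rceil\le2g$, we can apply Lemma~\ref{lem:partial} to $D'$. The classes of the resulting partial colouring are acyclic also in $D$. Indeed, a directed cycle of colour $a$ avoids the levels congruent to $a$, so it visits fewer than $m$ consecutive levels and is contained in $D'$.

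By Lemma~\ref{lem:greedy}, the uncoloured vertices can be partitioned into $g+1$ sets that are acyclic in $D'$. Split each of these in two according to the parity of the level. A directed cycle of $D$ inside one of the resulting sets would stay in a single level, and so would be contained in $D'$. Thus $\dic(D)\le q+2g+2\le(\Delta+\omega)/2+6\Delta^{5/6}$.
\end{proof}

It remains to make the error term depend only on $\Delta+1-\omega$. We do this by removing acyclic sets that meet all the largest bicliques. This strategy is due to Kostochka, Rabern and King for graphs (see \cite{king}), and a directed version with both degrees bounded appears in \cite{kp}. Acyclic transversals were studied earlier by Aharoni, Berger and Kfir \cite{abk}.

We need two known results. Hajnal \cite{hajnal} proved that any non-empty family $\mathcal{Q}$ of maximum cliques in a graph with clique number $\omega$ satisfies $|\bigcap\mathcal{Q}|+|\bigcup\mathcal{Q}|\ge2\omega$. Haxell \cite{haxell} proved that if the vertices of a graph with maximum degree at most $d$, where $d \ge 1$, are partitioned into sets of size at least $2d$, then some independent set meets all of them.

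\begin{lem}\label{lem:hitting}
Let $D$ be a digraph with out-degrees at most $\Delta$ and bicliques of size at most $\omega$. Suppose that $b=\Delta+1-\omega$ satisfies $1\le b\le\omega/17$. Then some acyclic set meets every biclique of size $\omega$.
\end{lem}

\begin{proof}
If some bicliques have a common vertex, then their union has size at most $\Delta+1=\omega+b$. So two bicliques of size $\omega$ that meet have at least $\omega-b>\omega/2$ common vertices, and meeting is an equivalence relation on these bicliques.

Let $Q_1,\dots,Q_r$ be an equivalence class. We show by induction that $|Q_1\cap\dots\cap Q_i|\ge\omega-b$. Given this for $i$, the sets $Q_1\cap\dots\cap Q_i$ and $Q_1\cap Q_{i+1}$ each contain more than half of $Q_1$, so $Q_1,\dots,Q_{i+1}$ have a common vertex. Their union then has size at most $\omega+b$, and Hajnal's inequality, applied to the graph of digons, gives the claim for $i+1$.

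For each class, choose a set of $16b$ vertices that is contained in all of its members. These sets are disjoint. A vertex in one of them has $\omega-1$ out-neighbours in a biclique of its own class, and so at most $b$ out-neighbours in the other sets. Thus each set sends at most $16b^2$ edges to the others. By averaging, in any non-empty subfamily some set receives at most $16b^2$ edges from the rest of the subfamily. We can therefore order the sets as $F_1,F_2,\dots$ so that each receives at most $16b^2$ edges from later ones.

Let $H$ be the undirected graph formed by the edges that go from some $F_j$ to some $F_i$ with $i<j$. Each $F_i$ is incident with at most $32b^2$ edges of $H$, so at least $8b$ of its vertices have degree at most $4b$ in $H$. By Haxell's theorem, we can choose one such vertex from each $F_i$ so that the chosen vertices are independent in $H$. All edges of $D$ between them go forwards, so they form the required acyclic set.
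\end{proof}

The two results of the introduction now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=18C_0$ and write $b=\Delta+1-\omega$. The case $b=0$ is Lemma~\ref{lem:greedy}. For fixed $b\ge1$ we use induction on $\omega$. If $\omega<17b$, then $1\le\Delta<18b$ and Lemma~\ref{lem:weak} gives the result.

Otherwise, extend the set given by Lemma~\ref{lem:hitting} to a maximal acyclic set $I$. By maximality, every vertex outside $I$ has an out-neighbour in $I$. Hence $D-I$ has out-degrees at most $\Delta-1$ and bicliques of size at most $\omega-1$. By induction, $\dic(D-I)\le(\Delta+1+\omega)/2-1+Cb^{5/6}$, and one more colour suffices for $I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
We use a reduction that goes back to \cite{kp}. Let $X$ be the set of vertices with out-degree at most $\Delta$, and let $Y=V(D)\setminus X$, so that the vertices of $Y$ have in-degree at most $\Delta$. Form $D^*$ by keeping the edges inside $X$, reversing the edges inside $Y$, deleting the edges from $Y$ to $X$, and then turning each edge from $X$ to $Y$ into a digon.

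The out-degree of $v$ in $D^*$ is $d_D^+(v)$ if $v\in X$, and $d_D^-(v)$ if $v\in Y$, so it is at most $\Delta$. Bicliques of $D^*$ have size at most $\dcl(D)$. A set that is acyclic in $D^*$ spans no edge of $D$ from $X$ to $Y$, and no directed cycle of $D$ inside $X$ or inside $Y$, so it is acyclic in $D$. The first statement follows by applying Theorem~\ref{thm:main} to $D^*$.

Now let $\Delta=\dmin(D)$ and $b=\Delta+1-\dcl(D)$, so that the right-hand side of \eqref{eqn:conj} is $\lceil\Delta+1-\eps b\rceil$. For $b\ge0$ we have shown that $\dic(D)\le\Delta+1-b/2+Cb^{5/6}$. This gives \eqref{eqn:conj} for any $\eps<1/2$ and all sufficiently large $b$. Choose $b_0\ge4$ such that $\eps=1/4$ works for all $b\ge b_0$. Then $\eps=1/b_0$ works for all digraphs, because for $b<b_0$ the right-hand side is at least $\Delta+1$ and Lemma~\ref{lem:greedy} applies.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

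We end by returning to the geometric mean $\dgeo=\dgeo(D)$. Kawarabayashi and Picasarri-Arrieta \cite{kp} also conjectured that $\dic(D)\le\lceil(\dgeo+1+\omega)/2\rceil$, where $\omega$ is the size of a largest biclique. Theorem~\ref{thm:main} gives this, up to a lower order term, whenever each vertex has equal in-degree and out-degree. In general, for $\dgeo\ge1$, it gives the weaker bound
\begin{equation}\label{eqn:geometric}
\dic(D)\le\frac{\omega+\sqrt{\omega^2+8\dgeo^2}}{4}+O(\dgeo^{5/6})\le\frac{\dgeo}{\sqrt2}+\Big(1-\frac1{\sqrt2}\Big)\omega+O(\dgeo^{5/6}).
\end{equation}
To see this, write $\dic(D)=x+1$, where we may assume that $x\ge\dgeo/2$. In a minimal induced subdigraph with the same dichromatic number, all in-degrees are at least $x$, so all out-degrees are at most $\dgeo^2/x\le2\dgeo$. Theorem~\ref{thm:main} then gives $x-\dgeo^2/(2x)\le\omega/2+O(\dgeo^{5/6})$. The left-hand side has derivative at least $1$ in $x$, and it equals $\omega/2$ at $x=\big(\omega+\sqrt{\omega^2+8\dgeo^2}\big)/4$. This proves the first inequality in \eqref{eqn:geometric}. The second follows from convexity in $\omega$, since $\omega\le\dgeo+1$. It would be interesting to replace $1-1/\sqrt2$ by $1/2$ here.

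Finally, we have not tried to optimise the exponent $5/6$ in Theorem~\ref{thm:main}, and it is natural to ask whether the error term can be replaced by a constant. This seems to require a new idea, because each step of a chain gains only a factor of $\omega/(\omega+g)$, and for small $g$ the chains become too long for us to control their conflicts.

\end{document}
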